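\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title{\textbf{Exact thresholds for one-way quantum key distribution via local asymptotic normality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In classical information theory, a sender can communicate secretly whenever the receiver has more Fisher information than the eavesdropper about some perturbation of the input. When the eavesdropper holds a quantum system, the classical argument runs into a larger version of the Fisher information. The error threshold of the BB84 protocol with one-way post-processing has accordingly been known only to lie between $12.9\%$ and $14.6\%$. In this paper, we show that the classical criterion holds with the smallest quantum Fisher information, that of the symmetric logarithmic derivative. We localize the input and solve the problem in a limiting model where the receiver has a Gaussian variable and the eavesdropper has a shifted pure state. The resulting code is then transferred to the original model, uniformly over the eavesdropper's system. We obtain the exact one-way thresholds against collective attacks for the BB84, six-state and CHSH protocols: $14.64\%$, $16.24\%$ and $9.18\%$. We also characterize the quantum channels of zero private capacity. In particular, a BB84 channel, a generalized amplitude damping channel or a one-mode phase-insensitive Gaussian channel has positive private capacity exactly when it is not antidegradable.
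\end{abstract}

\noindent\textit{Keywords and phrases}: quantum LAN, quantum key distribution, private capacity, Fisher information, Hardy's theorem.

\section{Introduction}

Quantum key distribution allows two parties, Alice and Bob, to produce a secret key over a channel controlled by an eavesdropper, Eve. Since every real channel is noisy, a basic characteristic of a protocol is its \textit{threshold}, the error rate below which a key can be produced. In the standard form of post-processing, public messages about the raw key travel only from Alice to Bob.

The one-way threshold of the BB84 protocol \cite{BB84} has been studied for a long time. Shor and Preskill \cite{SP} proved security up to $11.0\%$. Kraus, Gisin and Renner \cite{KGR} reached $12.4\%$ by letting Alice add noise to her bits. Smith, Renes and Smolin \cite{SRS} reached $12.9\%$ by combining added noise with repetition codes (see also \cite{KR}). On the other side, the attack of Fuchs et al.\ \cite{Fuchs} rules out a one-way key from $14.64\%$ on. For the six-state protocol \cite{Bruss} the corresponding bounds are about $14.6\%$ \cite{KR} and $16.3\%$ \cite{KGR}. For the device-independent protocol based on the CHSH value \cite{Acin}, added noise gives about $8.1\%$ \cite{Ho,WAP}. These are the best values known to us. There is a parallel gap for quantum channels. Antidegradable channels have zero private capacity, but for common noise models the known lower bounds vanish well before antidegradability sets in (cf.\ \cite{HW,KSW,LKAW}).

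In asymptotic statistics, a standard way to obtain sharp constants is local asymptotic normality (LAN). One restricts the parameter to a neighborhood of size $n^{-1/2}$, solves the problem in a Gaussian shift model, and carries the solution back. Kahn and Gu\c{t}\u{a} \cite{KG} established quantum LAN for states of full rank. Lahiry and Nussbaum \cite{LN} treated low-rank states, whose limit contains shifted pure states along with a classical Gaussian part, and used it to transfer minimax bounds. Quantum LAN has recently been applied to state conversion \cite{YT} and to cloning \cite{FW}. We apply the scheme of \cite{LN} to secrecy. Here the classical Gaussian model describes Bob, the shifted pure state is the worst case for Eve, and a pair of priors on the local parameter serves as the code.

Our contribution has three parts. First, we prove that secret communication is possible whenever Bob's Fisher information exceeds Eve's, both being defined by the symmetric logarithmic derivative (SLD). Weak signals do not achieve this, because their Holevo information is governed by the larger Bogoliubov--Kubo--Mori information. That is the origin of the value $12.4\%$. We use instead priors spread over many distances from the center, and show by Hardy's theorem \cite{Hardy} that Eve cannot exploit her quantum advantage at all distances at once. A related phenomenon in large deviation estimation was found by Hayashi \cite{Hay}. Obtaining priors by duality from an approximation problem is a familiar device in functional estimation \cite{LNS,CL}.

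Secondly, we determine the one-way thresholds of the three protocols above. In each case the threshold is the one imposed by an attack in which Eve measures every signal separately. Her quantum memory therefore does not lower it.

Finally, we show that a channel has zero private capacity if and only if the environment has at least as much SLD information as the receiver, for any number of uses. Estimation-based channel orders and private capacity are also the subject of the recent preprint \cite{Hirche}. We use no result from it, and we claim no novelty for the ``if'' half, which follows from standard facts.

\subsection{Outline of results}
Section 2 recalls Fisher information, key rates and private capacity. Section 3 contains the two local approximations, one for Bob and one for Eve. The Gaussian problem is solved in Theorem \ref{gauss} of Section 4. In Section 5 we transfer the solution to the i.i.d.\ model (Theorem \ref{main}) and obtain the thresholds (Theorem \ref{thresholds}). Private capacity is treated in Section 6. Appendix A contains the complex analysis, Appendix B the proofs of the theorems, and Appendix C the proofs of the technical lemmas.

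\subsection{Notation}
Hilbert spaces are finite dimensional, except for the oscillator. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, $\la R\ra$ for the expectation of an observable, and $\sigma_x,\sigma_y,\sigma_z$ for the Pauli matrices. Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D$, with natural logarithms, and $h$ is the binary entropy. Raw bits take the values $\pm1$. A binary symmetric channel of \textit{correlation} $\beta$ multiplies its input by an independent sign of mean $\beta$.

\section{Quantum information preliminaries}

\subsection{Binary channels under local parametrization}
A pair of states $\omega_+,\omega_-$ defines a channel with binary input. An input of mean $\theta\in[-1,1]$ produces the state
\[
\omega_\theta=\bar\omega+\theta\Delta,\qquad \bar\omega=\tfrac12(\omega_++\omega_-),\quad \Delta=\tfrac12(\omega_+-\omega_-).
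\]
We use the same formula for complex $\theta$. The SLD Fisher information at $\theta=0$ is
\begin{equation}\label{fisher}
\J(\omega_\pm)=\max_{L=L^*}\{2\Tr(\Delta L)-\Tr(\bar\omega L^2)\}.
\end{equation}
The maximum is attained at a solution of $\Delta=(L\bar\omega+\bar\omega L)/2$, which exists because $\Delta$ lives on the support of $\bar\omega$. For this $L$,
\begin{equation}\label{sld}
\Tr(\bar\omega L)=0,\qquad \Tr(\bar\omega L^2)=\Tr(\Delta L)=\J(\omega_\pm).
\end{equation}
For commuting states $\J$ is the classical Fisher information, and $\J$ does not increase under channels. It equals $\beta^2$ for a binary symmetric channel of correlation $\beta$, and $1-c^2$ for two pure states whose overlap has modulus $c$.

If a bit $X$ and a system $E$ have joint state $\sum_x|x\ra\la x|\otimes e_x$, we put
\[
\J(X|E)=\max_{L=L^*}\{2\Tr((e_+-e_-)L)-\Tr((e_++e_-)L^2)\}.
\]
For uniform $X$ this is (\ref{fisher}) for the conditional states.

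\subsection{Gaussian states}
Let $Q,P$ be the canonical observables, with vacuum variance $1/2$, and let $v(\alpha)=\sum_k\alpha^k|k\ra/\sqrt{k!}$. The shifted pure model with Fisher information $J$ is
\[
\phi_u=e^{-\alpha^2}|v(\alpha)\ra\la v(\bar\alpha)|,\qquad \alpha=\sqrt J\,u/2.
\]
For real $u$ this is a coherent state, and measuring $\sqrt{2/J}\,Q$ gives the law $N(u,1/J)$. The formula is entire in $u$. Since $\|v(\alpha)\|^2=e^{|\alpha|^2}$,
\begin{equation}\label{phinorm}
\|\phi_z\|_1=e^{J(\mathrm{Im}\,z)^2/2},\qquad z\in\mathbb C.
\end{equation}

\subsection{Key rates and private capacity}
After sifting, each round of a protocol leaves a bit $X$ with Alice, a bit $Y$ with Bob and a system $E$ with Eve. In a \textit{collective attack} the rounds are i.i.d., and their state belongs to the family $\A$ compatible with the observed statistics. Alice may map each block $X^n$ at random to a private variable $U$ and a public message $V$, both finite-valued. The one-way key rate is
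\[
r(\A)=\sup_{n,\;X^n\to(U,V)}\frac1n\Big[\inf_{\A}H(U|VE^n)-\sup_{\A}H(U|VY^n)\Big].
\]
Every smaller rate is achieved by one-way error correction and privacy amplification \cite{DW,Renner}.

For upper bounds we use the theorem of Ahlswede and Csisz\'ar \cite{AC}. If Eve holds a classical variable $Z$, the largest rate of any one-way protocol is
\begin{equation}\label{ac}
\max\,[I(U;Y|V)-I(U;Z|V)]
\end{equation}
over Markov chains $V-U-X-(Y,Z)$.

For a channel $\N$ with complementary channel $\N^c$, the private capacity is
\begin{equation}\label{priv}
\mathcal P(\N)=\sup_n\frac1n\sup\,[I(U;B^n)-I(U;E^n)],
\end{equation}
where the inner supremum is over ensembles of input states indexed by $U$ \cite{Dev,CWY}. The same difference is an achievable secrecy rate for any finite dimensional wiretap channel with classical input. A channel is \textit{antidegradable} if Eve can simulate Bob's output, and then $\mathcal P(\N)=0$.

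\section{Local asymptotic normality for wiretap channels}

Suppose that the input $\pm1$ gives Bob the state $\rho^B_\pm$ and Eve the state $\rho^E_\pm$. Alice sends $n$ independent inputs of mean $u/\sqrt n$, where $u$ is a local parameter.

\subsection{Classical LAN}
For Bob a single measurement, repeated on every output, is enough.

\begin{theorem}\label{bob}
Let $K=\J(\rho^B_\pm)>0$ and let $L$ be the corresponding SLD. Let $T_n$ be the sum of the outcomes of measuring $L$ on each factor of $(\rho^B_{u/\sqrt n})^{\otimes n}$, divided by $K\sqrt n$. For every real $u$, the law of $T_n$ converges weakly to $N(u,1/K)$.
\end{theorem}

\subsection{Quantum LAN}
For Eve we need only one direction of LAN, namely that her model is no more informative than a Gaussian one. We need it, however, for all her systems simultaneously. Let $\E_J$ be the class of entire functions that are real on $\mathbb R$ and satisfy
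\[
|f(z)|\le e^{J|z|^2/2},\qquad z\in\mathbb C.
\]
For a finitely supported real measure $\nu$ on $\mathbb R$, put $\|\nu\|_J=\sup_{f\in\E_J}|\int f\,d\nu|$.

\begin{theorem}\label{eve}
Let $\J(\rho^E_\pm)\le J$. Then for every $n$ and every $z\in\mathbb C$,
\begin{equation}\label{growth}
\big\|(\rho^E_{z/\sqrt n})^{\otimes n}\big\|_1\le e^{J|z|^2/2}.
\end{equation}
Moreover, for every finitely supported real measure $\nu$,
\[
\Big\|\int(\rho^E_{u/\sqrt n})^{\otimes n}\,\nu(du)\Big\|_1\le\|\nu\|_J,\qquad
\Big\|\int\phi_u\,\nu(du)\Big\|_1\le\|\nu\|_J .
\]
\end{theorem}

\textit{Comparison with other LAN results}
\begin{enumerate}
\item The results of \cite{KG,LN} construct channels in both directions, with constants depending on the dimension and the spectral gaps. Theorem \ref{eve} gives less, since it only bounds mixtures. In return it is free of both dependencies and holds for every $n$.
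\item By (\ref{phinorm}), the shifted pure model attains (\ref{growth}) on the imaginary axis. In this sense the rank one limit of \cite{LN} is the extreme case among models with information $J$.
\end{enumerate}

\section{Secrecy in the Gaussian model}

In the limiting model Alice chooses $u\in\mathbb R$, Bob observes $T\sim N(u,1/K)$, and Eve holds $\phi_u$. If $K\le J$, Eve can simulate Bob by measuring $Q$ and adding noise. The next theorem shows that this is the only obstruction. For a prior $\pi$ on $u$, write $p(\pi)$ for the probability that $|T|\le 2/\sqrt K$.

\begin{theorem}\label{gauss}
Let $0<J<K$ and $0<\delta\le1/20$. There exist finitely supported priors $\pi_0,\pi_1$ and a number $M>0$ such that
\begin{equation}\label{priors}
\|\pi_0-\pi_1\|_J\le\frac{2\delta}{M},\qquad p(\pi_0)\ge\frac{0.9}{M},\qquad p(\pi_1)\le\frac{\delta}{M}.
\end{equation}
If $U$ is uniform on $\{0,1\}$ and $u$ is drawn from $\pi_U$, then $I(U;T)\ge 3/(16M)$ and $I(U;E)\le\delta/M$.
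\end{theorem}

The prior $\pi_0$ has an atom of mass about $1/M$ at the origin, and all other atoms of both priors are far from it. For Eve, the distant atoms of $\pi_1$ imitate those of $\pi_0$ together with the atom at the origin. Bob's Gaussian has lighter tails, so he still notices that atom.

To pass from (\ref{priors}) to information we use the following lemma. Its first part is due to Bri\"et and Harremo\"es \cite{BH} and Audenaert \cite{Aud}. It is important here that both bounds are linear, because $M$ may be very large.

\begin{lemma}\label{info}
Let $U$ be uniform on $\{0,1\}$.

(a) If $E$ is in the state $\omega_U$, then $I(U;E)\le\frac12\|\omega_0-\omega_1\|_1\log2$.

(b) If an event determined by $T$ has probability $p_U$ given $U$, then $I(U;T)\ge(p_0-3p_1)/4$.
\end{lemma}

\section{Optimal thresholds for one-way key distribution}

\subsection{Transfer to the i.i.d.\ model}
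Combining Sections 3 and 4 gives our main theorem. The code depends on Eve only through the number $J$.

\begin{theorem}\label{main}
Let $0\le J<\J(\rho^B_\pm)$ and $0<\epsilon<1$. There exist $n$, a number $\kappa>0$, and a joint law of a uniform bit $U$ and an input word $W^n\in\{\pm1\}^n$, such that
\[
I(U;B^n)\ge\kappa\qquad\text{and}\qquad I(U;E^n)\le\epsilon\kappa
\]
for every pair $\rho^E_\pm$, of any dimension, with $\J(\rho^E_\pm)\le J$.
\end{theorem}

Alice does not choose her raw bits. Following Maurer \cite{Maurer}, she can nevertheless send $W_i$ by announcing $W_iX_i$. This gives the following version for keys.

\begin{theorem}\label{key}
Let $\beta>0$ and $J<\beta^2$. If every state in $\A$ satisfies $\la XY\ra\ge\beta$ and $\J(X|E)\le J$, then $r(\A)>0$.
\end{theorem}

\subsection{The three protocols}
All error rates below lie in $[0,1/2]$, and Eve may hold a purification. In the first two families Alice and Bob have a qubit each and obtain $X,Y$ by measuring $\sigma_z$.
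\begin{itemize}
\item $\A_{\rm BB84}(q_b,q_p)$ is defined by $\la\sigma_z\otimes\sigma_z\ra=1-2q_b$ and $\la\sigma_x\otimes\sigma_x\ra=1-2q_p$.
\item $\A_6(q)$ is defined by $\la\sigma_z\otimes\sigma_z\ra=\la\sigma_x\otimes\sigma_x\ra=-\la\sigma_y\otimes\sigma_y\ra=1-2q$.
\item In $\A_{\rm CHSH}(S,q)$, where $2\le S\le2\sqrt2$, the dimensions are arbitrary. Alice has $\pm1$-valued observables $A_0,A_1$ and Bob has $B_0,B_1,B_2$. The bits $X,Y$ are the outcomes of $A_0,B_2$, and
\[
\la A_0B_0+A_0B_1+A_1B_0-A_1B_1\ra=S,\qquad\la A_0B_2\ra=1-2q.
\]
\end{itemize}
The observed statistics bound $\J(X|E)$ through an uncertainty relation. Its proof is a Bessel inequality of the kind used in \cite{Bran}.

\begin{lemma}\label{uncert}
Let $X$ be the outcome of a $\pm1$-valued observable $A$ of Alice. If $R$ is a self-adjoint operator on the systems of Alice and Bob with $AR=-RA$, then
\[
\la R\ra^2\le\big(1-\J(X|E)\big)\la R^2\ra .
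\]
\end{lemma}

\begin{theorem}\label{thresholds}
The one-way key rates satisfy
\begin{align*}
r(\A_{\rm BB84}(q_b,q_p))>0&\iff(1-2q_b)^2+(1-2q_p)^2>1,\\
r(\A_6(q))>0&\iff 1-8q+12q^2-4q^3>0,\\
r(\A_{\rm CHSH}(S,q))>0&\iff(1-2q)^2+S^2/4>2.
\end{align*}
When the condition fails, no one-way protocol has positive rate, even against an attack in which Eve measures each round separately.
\end{theorem}

\textit{Comparison with earlier thresholds}
\begin{enumerate}
\item For BB84 with $q_b=q_p$, the threshold is $(1-1/\sqrt2)/2=0.1464\ldots$ The earlier lower bound is $12.9\%$, and the upper bound of \cite{Fuchs} is attained.
\item For the six-state protocol, the threshold is the only root $q_6=0.16243\ldots$ of the cubic in $[0,1/2]$. The earlier lower bound is $14.6\%$.
\item For the CHSH protocol with white noise, $S=2\sqrt2(1-2q)$, the threshold is $(1-\sqrt{2/3})/2=0.09175\ldots$ The earlier lower bound for this protocol is about $8.1\%$.
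\end{enumerate}
The hypotheses of Theorem \ref{key} leave room for small errors in the estimated statistics. For the two qubit protocols the block length is fixed as the number of rounds grows, so the de Finetti reduction of \cite{Renner} extends the positive rates to general attacks.

\section{Positivity of the private capacity}

Theorem \ref{main} supplies the harder half of the following characterization.

\begin{theorem}\label{char}
A finite dimensional channel has $\mathcal P(\N)=0$ if and only if
\begin{equation}\label{order}
\J\big(\N^{\otimes\ell}(\rho_\pm)\big)\le\J\big((\N^c)^{\otimes\ell}(\rho_\pm)\big)
\end{equation}
for every $\ell\ge1$ and every pair of input states $\rho_\pm$.
\end{theorem}

For several standard families the case $\ell=1$ already decides the question. The \textit{BB84 channel} applies independent bit and phase flips with probabilities $q_b,q_p\le1/2$. The \textit{generalized amplitude damping channel} with damping $\gamma$ is a mixture of the two amplitude damping channels, towards $|0\ra$ and towards $|1\ra$, with this $\gamma$. The \textit{Gaussian channel} with gain $\tau>0$ and noise $y\ge|1-\tau|/2$ is defined by
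\[
\N^*(e^{i(aQ+bP)})=e^{i\sqrt\tau(aQ+bP)}e^{-y(a^2+b^2)/2}.
\]

\begin{theorem}\label{channels}
(a) A qubit channel has positive private capacity if the two largest singular values of the linear part of its Bloch map satisfy $s_1^2+s_2^2>1$.

(b) The BB84 channel has positive private capacity if and only if $(1-2q_b)^2+(1-2q_p)^2>1$. The generalized amplitude damping channel has positive private capacity if and only if $\gamma<1/2$.

(c) The Gaussian channel has positive private capacity if and only if $y<\tau/2$. Two coherent input states and homodyne detection suffice.

(d) The qubit depolarizing channel has positive private capacity whenever its total Pauli error probability is below $3q_6/2=0.2436\ldots$

In (b) and (c), the channel is antidegradable whenever the condition fails.
\end{theorem}

For a thermal attenuator with transmissivity $\tau$ and mean environment photon number $N$, the condition in (c) reads $\tau>(2N+1)/(2N+2)$. The value in (d) may be compared with $0.219$, which follows from \cite{KR}, and with the antidegradability bound $1/4$.

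\section{Discussion}

Our results concern positivity only. The priors of Theorem \ref{gauss} come from a compactness argument, which gives no explicit bound on the block length or on the rate. We expect the rates near the thresholds to be far too small for practical use. It would be interesting to find their true order.

Three further questions remain. For the depolarizing channel we have not decided the interval between $0.2436\ldots$ and $1/4$. By Theorem \ref{char}, this depends on whether (\ref{order}) can fail there for some $\ell$. For the CHSH protocol we have treated collective attacks only. Finally, our code words are mixed states, so the argument does not give positive quantum capacity.

\appendix

\section{Complex analytic tools}

The first lemma is a form of Hardy's theorem \cite{Hardy}. We include a proof.

\begin{lemma}\label{hardy}
Let $0<J<K'$ and $f\in\E_J$. If $|f(x)|\le Ce^{-K'x^2/2}$ for all real $x$ of sufficiently large modulus, then $f=0$.
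\end{lemma}

\begin{proof}
After enlarging $C$, the bound holds on all of $\mathbb R$. The function $f(z)f(-z)$ is even, so it equals $g(z^2)$ for an entire function $g(w)=\sum g_kw^k$. We have $|g(w)|\le e^{J|w|}$ on $\mathbb C$ and $|g(x)|\le C^2e^{-K'x}$ for $x\ge0$.

Cauchy's estimate gives $|g_k|\le(eJ/k)^k$ for $k\ge1$. Hence $\sum k!\,g_ks^{-k-1}$ converges absolutely for $|s|>J$ and tends to $0$ at infinity. The Laplace transform $\int_0^\infty g(x)e^{-sx}dx$ is holomorphic for $\mathrm{Re}\,s>-K'$. By termwise integration, the two functions agree for real $s>J$.

Since $J<K'$, the disc $|s|\le J$ lies inside this half-plane. The two domains therefore cover $\mathbb C$ and have connected intersection. The two functions thus define an entire function vanishing at infinity, which must be zero. So $g=0$, and hence $f=0$.
\end{proof}

The second lemma is its dual. The value at the origin can be extrapolated from distant points, with coefficients that are small against the Gaussian weight of parameter $K'$.

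\begin{lemma}\label{extra}
Let $0<J<K'$ and $\delta,R>0$. There exist distinct real points $u_1,\dots,u_m$ with $|u_j|\ge R$ and real numbers $c_1,\dots,c_m$ such that
\[
\sum_j|c_j|e^{-K'u_j^2/2}\le\delta,\qquad\sup_{f\in\E_J}\Big|f(0)-\sum_jc_jf(u_j)\Big|\le\delta .
\]
\end{lemma}

\begin{proof}
The class $\E_J$ is convex and invariant under $f\mapsto-f$. By Montel's theorem it is compact for locally uniform convergence. Consider its open subsets
\[
\mathcal O=\{f:|f(0)|<\delta\},\qquad \mathcal O_u=\{f:\delta e^{K'u^2/2}|f(u)|>1\},\quad|u|\ge R.
\]
A function lying in no $\mathcal O_u$ is zero by Lemma \ref{hardy}, and so lies in $\mathcal O$. Hence these sets cover $\E_J$. Choose a finite subcover $\mathcal O,\mathcal O_{u_1},\dots,\mathcal O_{u_m}$ with $m\ge1$.

Let $\mathcal C=\{c\in\mathbb R^m:\sum|c_j|e^{-K'u_j^2/2}\le\delta\}$. For every $f\in\E_J$,
\[
\min_{c\in\mathcal C}\Big[f(0)-\sum_jc_jf(u_j)\Big]=f(0)-\delta\max_je^{K'u_j^2/2}|f(u_j)|\le\delta .
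\]
The inequality is clear for $f\in\mathcal O$. For $f\in\mathcal O_{u_j}$ it follows from $f(0)\le1$.

The vectors $(f(0),f(u_1),\dots,f(u_m))$ form a compact convex subset of $\mathbb R^{m+1}$, and the bracket is affine in this vector and in $c$. By the minimax theorem, one $c\in\mathcal C$ makes the bracket at most $\delta$ for all $f$. Replacing $f$ by $-f$ gives the absolute value.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{bob}]
By (\ref{sld}), a measurement of $L$ in the state $\rho^B_\theta$ has mean $\theta K$ and variance $K+O(\theta)$. The outcomes are independent and bounded by $\|L\|$. With $\theta=u/\sqrt n$, the statistic $T_n$ has mean $u$ and variance tending to $1/K$. Lindeberg's theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eve}]
Write $\rho^E_z=\bar\omega+z\Delta$. Let $L$ be the SLD and put $J_0=\Tr(\bar\omega L^2)\le J$. With $C_z=\mathbf 1+zL/2$,
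\[
\bar\omega+z\Delta=C_z\bar\omega C_z-\frac{z^2}{4}L\bar\omega L .
\]
The operator $C_z$ is normal. By the Cauchy--Schwarz inequality and (\ref{sld}),
\[
\|C_z\bar\omega C_z\|_1\le\|C_z\bar\omega^{1/2}\|_2\|\bar\omega^{1/2}C_z\|_2=\Tr(\bar\omega C_z^*C_z)=1+\frac{|z|^2J_0}{4}.
\]
Also $\|L\bar\omega L\|_1=J_0$. Therefore $\|\rho^E_z\|_1\le1+J|z|^2/2$. The trace norm is multiplicative on tensor products, so the left side of (\ref{growth}) is at most $(1+J|z|^2/(2n))^n\le e^{J|z|^2/2}$.

Now let $O$ be self-adjoint with $\|O\|\le1$. The function $z\mapsto\Tr[O(\rho^E_{z/\sqrt n})^{\otimes n}]$ is a polynomial, is real on $\mathbb R$, and belongs to $\E_J$ by (\ref{growth}). Integrating against $\nu$ and maximizing over $O$ proves the first bound on mixtures. The second follows in the same way from (\ref{phinorm}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Fix $K'\in(J,K)$ and put $a=2/\sqrt K$. Choose $R>a$ so large that $K(|u|-a)^2\ge K'u^2$ for $|u|\ge R$. The Gaussian tail bound gives
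\begin{equation}\label{tail}
\Pr\nolimits_u(|T|\le a)\le e^{-K(|u|-a)^2/2}\le e^{-K'u^2/2},\qquad|u|\ge R.
\end{equation}
At the origin, $\Pr_0(|T|\le a)>0.95$.

Take $u_j,c_j$ from Lemma \ref{extra}, and put $c_0=\sum_jc_j$. The constant function $1$ belongs to $\E_J$, so $|1-c_0|\le\delta$. Write $c_j=c_j^+-c_j^-$ for the positive and negative parts, and let $\mathbf e_u$ be the unit mass at $u$. Define
\[
M=\sum_jc_j^+=c_0+\sum_jc_j^-,\qquad
\pi_0=\frac1M\Big(c_0\mathbf e_0+\sum_jc_j^-\mathbf e_{u_j}\Big),\qquad
\pi_1=\frac1M\sum_jc_j^+\mathbf e_{u_j}.
\]
Since $c_0>0$, both are probability measures. For $f\in\E_J$,
\[
M\Big|\int f\,d(\pi_0-\pi_1)\Big|=\Big|c_0f(0)-\sum_jc_jf(u_j)\Big|\le|1-c_0|+\delta\le2\delta .
\]
Next, $Mp(\pi_0)\ge0.95(1-\delta)\ge0.9$. By (\ref{tail}), $Mp(\pi_1)\le\sum_j|c_j|e^{-K'u_j^2/2}\le\delta$. This proves (\ref{priors}).

Lemma \ref{info}(b) gives $I(U;T)\ge(0.9-3\delta)/(4M)\ge3/(16M)$. Eve's two states are supported on the span of finitely many coherent vectors. By Theorem \ref{eve} their difference has trace norm at most $2\delta/M$, and Lemma \ref{info}(a) gives $I(U;E)\le\delta/M$.
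\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $K=\J(\rho^B_\pm)$. By increasing $J$ we may assume $0<J<K$. Apply Theorem \ref{gauss} with $\delta=\epsilon/20$, and put $\kappa=1/(6M)$. Let $n$ exceed $u^2$ for every atom $u$ of the two priors.

Alice draws a uniform bit $U$ and then $u$ from $\pi_U$. Given $u$, she draws $W_1,\dots,W_n$ independently with mean $u/\sqrt n$. Conditionally on $U=i$, Eve's state is $\int(\rho^E_{u/\sqrt n})^{\otimes n}\pi_i(du)$, and Bob's state has the same form.

By Theorem \ref{eve}, (\ref{priors}) and Lemma \ref{info}(a),
\[
I(U;E^n)\le\delta/M\le\epsilon\kappa .
\]
This holds for every such $n$ and every pair with $\J(\rho^E_\pm)\le J$.

Let $p_{i,n}$ be the probability that $|T_n|\le2/\sqrt K$ given $U=i$. The priors have finite support, so Theorem \ref{bob} gives $p_{i,n}\to p(\pi_i)$. By data processing and Lemma \ref{info}(b),
\[
\liminf_nI(U;B^n)\ge\frac{p(\pi_0)-3p(\pi_1)}{4}\ge\frac{3}{16M}>\kappa .
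\]
Any sufficiently large $n$ will therefore do, and the choice does not involve $\rho^E_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take $(U,W^n)$ from Theorem \ref{main}, with $\epsilon=1/2$ and with Bob's channel binary symmetric of correlation $\beta$. Alice generates $(U,W^n)$ independently of the raw data and announces $V=(V_1,\dots,V_n)$, where $V_i=W_iX_i$.

Bob computes $V_iY_i=W_i(X_iY_i)$. This is the output of a memoryless binary symmetric channel of correlation at least $\beta$, which can be degraded to correlation $\beta$. Hence $H(U|VY^n)\le\log2-\kappa$.

Given $W_i=w$, Eve's system $(V_i,E_i)$ is in the state $\omega_w=\sum_v|v\ra\la v|\otimes e_{vw}$, independently across rounds. For this pair,
\[
\bar\omega=\tfrac12\sum_v|v\ra\la v|\otimes(e_++e_-),\qquad
\Delta=\tfrac12\sum_vv|v\ra\la v|\otimes(e_+-e_-).
\]
Let $L$ solve $e_+-e_-=\frac12[L(e_++e_-)+(e_++e_-)L]$. Then $\sum_vv|v\ra\la v|\otimes L$ is an SLD for $\omega_\pm$, and
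\[
\J(\omega_\pm)=\Tr((e_++e_-)L^2)=\J(X|E)\le J.
\]
Hence $H(U|VE^n)\ge\log2-\kappa/2$ throughout $\A$. It follows that $r(\A)\ge\kappa/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thresholds}]
\textbf{Lower Bound}

We bound $\J(X|E)$ by Lemma \ref{uncert} and then apply Theorem \ref{key}.

For BB84 take $R=\sigma_x\otimes\sigma_x$. Then
\begin{equation}\label{jbb}
\J(X|E)\le1-(1-2q_p)^2 .
\end{equation}

For the six-state protocol take $R=\sigma_x\otimes\sigma_x-\sigma_y\otimes\sigma_y$. Here $\la R\ra=2(1-2q)$. Also $R^2=2+2\sigma_z\otimes\sigma_z$, so $\la R^2\ra=4(1-q)$. Thus
\begin{equation}\label{jsix}
\J(X|E)\le1-\frac{(1-2q)^2}{1-q}=\frac{q(3-4q)}{1-q}.
\end{equation}

For the CHSH protocol put
\[
C=\tfrac12(A_0A_1+A_1A_0),\qquad A_\perp=A_1-CA_0,\qquad B_\pm=\tfrac12(B_0\pm B_1).
\]
The operator $C$ commutes with $A_0$ and $A_1$. Hence $A_\perp$ is self-adjoint, anticommutes with $A_0$, and has square $\mathbf 1-C^2$. The operators $B_+,B_-$ anticommute, and $B_+^2+B_-^2=\mathbf 1$. With $G=A_0(B_++CB_-)$ and $R=A_\perp B_-$, we get
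\[
S/2=\la G\ra+\la R\ra,\qquad G^2+R^2=(B_+^2+C^2B_-^2)+(\mathbf 1-C^2)B_-^2=\mathbf 1 .
\]
By Lemma \ref{uncert} and the Cauchy--Schwarz inequality,
\[
S/2\le\la G^2\ra^{1/2}+(1-\J(X|E))^{1/2}\la R^2\ra^{1/2}\le(2-\J(X|E))^{1/2}.
\]
That is,
\begin{equation}\label{jchsh}
\J(X|E)\le2-S^2/4 .
\end{equation}

In each case, the condition in the theorem says that $\la XY\ra^2$ exceeds the right side of (\ref{jbb}), (\ref{jsix}) or (\ref{jchsh}). Theorem \ref{key} then gives a positive rate.

\textbf{Upper Bound}

We use the known attacks (cf.\ \cite{Fuchs,KGR,Acin}). For probabilities $p_{ij}$, $i,j\in\{0,1\}$, consider the state
\[
\sum_{i,j}\sqrt{p_{ij}}\,(\mathbf 1\otimes\sigma_x^i\sigma_z^j)|\Phi\ra\otimes|i,j\ra_E,\qquad|\Phi\ra=(|00\ra+|11\ra)/\sqrt2 .
\]
Given $X=x$, Eve's first register equals $i$ with probability $p_i=p_{i0}+p_{i1}$. Her second register is then proportional to $\sqrt{p_{i0}}|0\ra+x\sqrt{p_{i1}}|1\ra$. She reads $i$ and measures $\sigma_x$ on the second register. Her outcome $Z$ consists of the label $i$ and the output of a binary symmetric channel of correlation $k_i=2\sqrt{p_{i0}p_{i1}}/p_i$. Put
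\[
\Lambda=\sum_ip_ik_i^2=\sum_i\frac{4p_{i0}p_{i1}}{p_i},
\]
omitting terms with $p_i=0$. We make the following choices.
\begin{itemize}
\item For BB84, let $i$ and $j$ be independent with means $q_b$ and $q_p$. Then $\Lambda=4q_p(1-q_p)$.
\item For the six-state protocol, let $p_{00}=1-3q/2$ and let the other three probabilities be $q/2$. Then $\Lambda=q(3-4q)/(1-q)$.
\item For the CHSH protocol, put $c=(S^2/4-1)^{1/2}$, $p_{00}=(1+c)/2$ and $p_{01}=(1-c)/2$. Take $A_0=\sigma_z$, $A_1=\sigma_x$ and $B_{0},B_1=(\sigma_z\pm c\sigma_x)/\sqrt{1+c^2}$. The CHSH value is $2\sqrt{1+c^2}=S$. Let $B_2$ be $\sigma_z$ times an independent sign of mean $1-2q$, stored in Bob's device. Then $\Lambda=1-c^2=2-S^2/4$.
\end{itemize}
Each attack belongs to the corresponding family, and $\Lambda$ equals the right side of (\ref{jbb}), (\ref{jsix}) or (\ref{jchsh}). The channel from $X$ to $Y$ is binary symmetric, with correlation $\beta=\la XY\ra$. When the condition of the theorem fails, $\Lambda\ge\beta^2$.

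We now compare the two classical channels as in \cite{RP}. Let $F(\mu)=I(X;Z)-I(X;Y)$ when $X$ has mean $\mu$. For $|\mu|<1$,
\[
F''(\mu)=\frac{\beta^2}{1-\beta^2\mu^2}-\sum_ip_i\frac{k_i^2}{1-k_i^2\mu^2}\le0,
\]
because $s\mapsto s/(1-s\mu^2)$ is convex and increasing on $[0,1]$. For any law of $X$ and any Markov chain $U-X-(Y,Z)$, let $\mu_U$ be the conditional mean of $X$. Concavity gives
\[
I(U;Z)-I(U;Y)=F(\mu)-\mathbb E\,F(\mu_U)\ge0 .
\]
Applying this conditionally on $V$ shows that (\ref{ac}) is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
If (\ref{order}) fails for some $\ell$ and $\rho_\pm$, apply Theorem \ref{main} to the output pairs of $\N^{\otimes\ell}$ and its complement. We obtain an ensemble on $n\ell$ uses with $I(U;B)>I(U;E)$. By (\ref{priv}), $\mathcal P(\N)>0$.

Conversely, assume (\ref{order}). Let $\rho,\omega$ be inputs to $\N^{\otimes\ell}$ with the support of $\rho$ contained in that of $\omega$. Put $\omega_t=\omega+t(\rho-\omega)$ for $0<t<1$. For small $s$ the operators $\omega_t\pm s(\rho-\omega)$ are states, and $\J$ is quadratic in $s$. So (\ref{order}) says that the SLD information of $t\mapsto\omega_t^B$ is at most that of $t\mapsto\omega_t^E$.

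Let $\lambda_a$ be the nonzero eigenvalues of $\omega^E_t$, and let $d_{ab}$ be the entries of $\rho^E-\omega^E$ in its eigenbasis. The logarithmic mean is at most the arithmetic mean, so Eve's SLD information satisfies
\[
\sum_{a,b}\frac{2|d_{ab}|^2}{\lambda_a+\lambda_b}\le\sum_{a,b}|d_{ab}|^2\frac{\log\lambda_a-\log\lambda_b}{\lambda_a-\lambda_b}=\frac{d^2}{dt^2}D(\omega^E_t\|\omega^E).
\]
The quotient is read as $1/\lambda_a$ when $\lambda_a=\lambda_b$.

For any measurement $\mathcal M$ of Bob, the second derivative of $D(\mathcal M\omega^B_t\|\mathcal M\omega^B)$ is a classical Fisher information. It is therefore at most Bob's SLD information. Both relative entropies vanish at $t=0$ together with their first derivatives. Integrating twice gives
\[
D(\mathcal M\rho^B\|\mathcal M\omega^B)\le D(\rho^E\|\omega^E).
\]
Apply this to $\rho^{\otimes k}$ and $\omega^{\otimes k}$. By the theorem of Hiai and Petz \cite{HP}, the supremum of the left side over $\mathcal M$, divided by $k$, tends to $D(\rho^B\|\omega^B)$. Hence $D(\rho^B\|\omega^B)\le D(\rho^E\|\omega^E)$.

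Finally let $\rho$ range over the members of an ensemble, with $\omega$ their average. Averaging gives $I(U;B^\ell)\le I(U;E^\ell)$. Thus $\mathcal P(\N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{channels}]
(a) After unitaries at the input and the output, the linear part of the Bloch map is diagonal, with entries of modulus $s_1$ along $z$ and $s_2$ along $x$. Let $\rho_\pm$ be the eigenstates of $\sigma_z$. Taking $L$ proportional to $\sigma_z$ in (\ref{fisher}) gives $\J(\rho^B_\pm)\ge s_1^2$. The same inputs arise when Alice measures $\sigma_z$ on one half of $|\Phi\ra$ and sends the other half. Lemma \ref{uncert} with $R=\sigma_x\otimes\sigma_x$ then gives $\J(\rho^E_\pm)\le1-s_2^2$. Now apply Theorem \ref{char}.

(b) For the BB84 channel, the two largest singular values are $a=1-2q_b$ and $b=1-2q_p$, so sufficiency follows from (a). A channel is antidegradable if and only if its Choi state has a symmetric extension on the output system \cite{ML}. By \cite{Chen}, a two-qubit state has such an extension if and only if
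\[
\Tr\rho_B^2\ge\Tr\rho_{AB}^2-4\sqrt{\det\rho_{AB}} .
\]
Here the left side is $1/2$, and the right side is
\[
\tfrac14(1+a^2)(1+b^2)-\tfrac14(1-a^2)(1-b^2)=\tfrac12(a^2+b^2).
\]
So the channel is antidegradable when $a^2+b^2\le1$.

For generalized amplitude damping, $s_1=s_2=\sqrt{1-\gamma}$, and (a) applies when $\gamma<1/2$. For $\gamma\ge1/2$ both amplitude damping channels are antidegradable. So is their mixture, since symmetric extendibility is a convex condition (cf.\ \cite{KSW}).

(c) Put $m=y/\tau$ and suppose $m<1/2$. Use the coherent states $\psi_\pm=e^{\mp idP}|0\ra$ with $d>0$. Bob's homodyne outcome has mean $\pm\sqrt\tau d$ and variance $\tau(1/2+m)$. Taking $L$ proportional to this outcome in (\ref{fisher}), his Fisher information is at least
\[
K_d=\frac{2d^2}{1+2m+2d^2}.
\]
By approximating $L$ in mean square by step functions, a finite quantization of the outcome retains any value below $K_d$.

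Let $\mathcal V$ be a Stinespring isometry of the channel. Put $\lambda=1/(1+2m)$, and let $\Gamma=e^{-2id\lambda P/\sqrt\tau}$ act on Bob's output. The unit vectors $\mathcal V\psi_+$ and $\Gamma\mathcal V\psi_-$ purify Eve's two states. Their overlap is
\[
c=\la0|e^{idP}\N^*(\Gamma)e^{idP}|0\ra=e^{-d^2(1-\lambda)^2-2md^2\lambda^2}=e^{-2md^2/(1+2m)} .
\]
We give Eve these vectors, which can only help her. They span a space of dimension at most two, and their Fisher information is
\[
1-c^2\le\frac{4md^2}{1+2m}.
\]
Since $2m<1$, this is below $K_d$ for small $d$. Theorem \ref{main} and the coding theorem for finite dimensional wiretap channels give a positive secrecy rate.

Suppose now that $y\ge\tau/2$. If $\tau\ge1/2$, a quantum-limited amplifier of gain $2\tau$ followed by a pure loss of transmissivity $1/2$ has gain $\tau$ and noise $\tau/2$. Adding classical noise $y-\tau/2$ gives $\N$. If $\tau<1/2$, then $\N$ is a pure loss of transmissivity $1/2$, followed by a pure loss of transmissivity $2\tau$ and classical noise $y-(1-\tau)/2$. In both cases Eve holds the other output of a balanced beam splitter and can apply the remaining operations herself. So $\N$ is antidegradable (cf.\ \cite{LKAW}).

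(d) If the total Pauli error probability is $3q/2$, the Choi state belongs to $\A_6(q)$. For the eigenstates of $\sigma_z$ we have $\J(\rho^B_\pm)=(1-2q)^2$, while $\J(\rho^E_\pm)$ is bounded by (\ref{jsix}). Hence (\ref{order}) fails for $q<q_6$.
\end{proof}

\section{Proof of technical lemmas}

\begin{proof}[Proof of Lemma \ref{info}]
(a) We follow the argument of \cite{Aud}. Restrict to the support of $\omega_0+\omega_1$, and put $\Theta=\omega_1-\omega_0$ and $\omega_t=\omega_0+t\Theta$. For $0<t<1$,
\[
-\frac{d^2}{dt^2}H(\omega_t)=\Tr[\Theta\,\mathcal T_t(\Theta)],\qquad
\mathcal T_t(O)=\int_0^\infty(\omega_t+s)^{-1}O(\omega_t+s)^{-1}ds .
\]
The map $\mathcal T_t$ is positive and sends $\omega_t$ to $\mathbf 1$. Since $-\omega_t/(1-t)\le\Theta\le\omega_t/t$, we get
\[
-\frac{\mathbf 1}{1-t}\le\mathcal T_t(\Theta)\le\frac{\mathbf 1}{t}.
\]
The positive and negative parts of $\Theta$ both have trace $\eta=\|\Theta\|_1/2$. Therefore
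\[
\Tr[\Theta\,\mathcal T_t(\Theta)]\le\eta\Big(\frac1t+\frac1{1-t}\Big)=-\eta\,h''(t).
\]
Thus $H(\omega_t)-\eta h(t)$ is convex, and it is continuous on $[0,1]$. Comparing its values at $0$, $1/2$ and $1$ gives $I(U;E)\le\eta\log2$.

(b) We may assume $p_0+p_1>0$. The event has probability $(p_0+p_1)/2$. Given the event, $U=0$ has probability $(1+x)/2$, where $x=(p_0-p_1)/(p_0+p_1)$. We have $\log2-h((1+x)/2)\ge x^2/2$, and the complementary event contributes a nonnegative amount. Hence
\[
I(U;T)\ge\frac{(p_0-p_1)^2}{4(p_0+p_1)}\ge\frac{p_0-3p_1}{4}.
\]
The last step uses $(p_0-p_1)^2=(p_0+p_1)(p_0-3p_1)+4p_1^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{uncert}]
Let $\psi$ purify the joint state, and let $L$ attain the maximum defining $J_0=\J(X|E)$. Then $\la AL\ra=\la L^2\ra=J_0$, and $J_0\le1$ by the Cauchy--Schwarz inequality. The claim is immediate if $J_0=0$ or $\la R^2\ra=0$.

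Otherwise, note that $L$ acts on Eve's system and so commutes with $A$ and $R$. The self-adjoint operators $AL$ and $R$ therefore anticommute. It follows that $AL\psi$ and $R\psi$ are orthogonal for the real inner product $\mathrm{Re}\la\cdot|\cdot\ra$. Bessel's inequality for the unit vector $\psi$ gives
\[
1\ge\frac{\la AL\ra^2}{\la L^2\ra}+\frac{\la R\ra^2}{\la R^2\ra}=J_0+\frac{\la R\ra^2}{\la R^2\ra}.\qedhere
\]
\end{proof}

\end{document}
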